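\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Marked length spectrum rigidity for dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a dispersing billiard table without cusps, in the plane or in a flat torus, is determined up to isometry by the marked lengths of its periodic orbits. The sides need only be $C^3$ and the horizon may be infinite. For Sinai billiards the homologically trivial orbits suffice. In particular, a periodic Lorentz gas is determined by its closed orbits. The main step is an abelian Livshits theorem, which recovers the Liouville current from these data.
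\end{abstract}
\maketitle

\section{Introduction}

Lengths of periodic orbits are among the basic invariants of a flow. For the billiard flow in a domain $Q$, a periodic orbit $c$ also has a topological type, which records the sides that $c$ hits and the way it winds around the holes of $Q$. The function
$$
\operatorname{type}(c)\mapsto\operatorname{length}(c)
$$
is the {\it marked length spectrum} of $Q$. Background on billiards can be found in the book of N.~Chernov and R.~Markarian~\cite{CM}.

The inverse problem is to recover $Q$ from this function. For closed negatively curved surfaces the analogous problem was solved by J.-P.~Otal~\cite{O1} and C.~Croke~\cite{Cr}, and their theorem has been extended to nonpositive curvature and to cone metrics~\cite{CFF,BL,Co}. The billiard counterparts of such surfaces are the dispersing billiards of Ya.~Sinai~\cite{Si}, for which much less is known. For open dispersing billiards, B\'alint, De Simoi, Kaloshin and Leguil recovered the Lyapunov exponents of periodic orbits and the curvature at points of period two~\cite{BDKL}. The last three authors recovered the whole table when it is analytic, symmetric and generic~\cite{DKL}.

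The closest result to ours is due to D.~Finamore and M.~Leguil~\cite{FL}. They adapted Otal's method to show that a Sinai billiard with finite horizon is determined by an {\it enriched} marked length spectrum. This invariant also contains the lengths of closed curves which creep along the scatterers and are not billiard orbits. To the best of our knowledge, it has remained open whether the true orbits are enough. The difficulty is that many types are not realized by any orbit, so that only part of the input to Otal's method is available.

Incomplete data of another kind were handled by A.~Gogolev and F.~Rodriguez Hertz~\cite{GRH}. They showed that the periodic cycle functionals of contractible loops determine a cocycle over a transitive Anosov flow up to a coboundary and a closed 1-form. If the flow is homologically full, then so do the homologically trivial periodic orbits. For geodesic flows time reversal disposes of the 1-form, and the whole length spectrum is recovered.

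Here we carry this idea over to billiards and solve the inverse problem. We show that two dispersing tables without cusps which have the same marked length spectrum are isometric (Theorem~\ref{thm_main}). This covers all Sinai billiards, with finite or infinite horizon, and all bounded planar domains with dispersing $C^3$ sides and corner angles in $(0,\pi)$. Straight sides are allowed too, provided that almost every orbit hits a curved one. For Sinai billiards we prove more: it is enough that every homologically trivial periodic orbit of the first table has a counterpart of the same length in the second (Theorem~\ref{thm_sharp}).

The reason is that a periodic cycle functional measures the Liouville mass of a whole box of geodesics, but it only involves the four geodesics at the corners of the box. So it does not matter that the box is full of creeping curves, as long as its corners lie in a horseshoe of true orbits. Such horseshoes exhaust the Liouville measure, and time reversal lets us cancel homology classes inside them.

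\subsection*{Organization}
In Section~2 we define the class of tables, unfold a table into a CAT(0) plane and introduce its Liouville current. Section~3 is devoted to periodic cycle functionals and to an abelian Livshits theorem for semigroups. In Section~4 we construct the horseshoes. In Section~5 we show that the Liouville current determines the table. The rigidity theorems are stated and deduced in Section~6, which ends with a question.

\subsection*{Notation}
We write $[c]\in H_1(Q,\Z)$ for the class of a loop $c$. When two tables $Q_1$, $Q_2$ are present, objects attached to $Q_i$ carry the subscript $i$. The letter $C$ stands for constants which depend only on the table and its unfolding.

\section{Hyperbolic tables and their unfoldings}

We begin with the class of billiards to which our results apply.

\begin{definition}
A {\it table} is a compact connected subsurface $Q$ of the Euclidean plane or of a flat 2-torus, bounded by finitely many $C^3$ curves called {\it sides}. A side is a simple closed curve or a compact arc. Different sides meet only at common endpoints, called {\it corners}, where the interior angle lies in $(0,\pi)$. Each side is either straight or {\it dispersing}. The latter means that it bends away from $Q$, as the boundary of a convex obstacle does, with curvature $\kappa>0$ everywhere. The table is {\it hyperbolic} if almost every billiard orbit hits a dispersing side.
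\end{definition}

If $\partial Q\ne\varnothing$ and all sides are dispersing, then $Q$ is hyperbolic. So is a rectangle with dispersing obstacles inside. A {\it Sinai table} is the complement in a torus of a finite nonempty family of convex scatterers with disjoint closures and smooth dispersing boundaries of class $C^3$. By Sinai's theorem, the billiard flow of a Sinai table is ergodic~\cite{Si}.

A billiard trajectory is {\it regular} if it avoids the corners and is never tangent to a side. Almost every orbit is regular~\cite[Chapter 2]{CM}. Periodic orbits are always understood to be regular, and they may be traversed several times.

A {\it billiard loop} is a closed curve $c$ in $Q$ which avoids the corners and for which $c^{-1}(\partial Q)$ is finite. Two billiard loops have the same {\it type} if, after reparametrization, they are homotopic through billiard loops with $c^{-1}(\partial Q)$ fixed. If $Q$ is simply connected, the type is just the cyclic sequence of sides visited. A {\it marking} is a homeomorphism $\Phi\colon Q_1\to Q_2$ between tables which maps the set of corners onto the set of corners. It carries types to types.

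\subsection{The unfolding}
Gluing copies of a table into a CAT(0) space is an idea of Burago, Ferleger and Kononenko~\cite{BFK}. Unfoldings were applied to rigidity in~\cite{DELS} for polygons and in~\cite{FL} for Sinai tables. We use~\cite{BH} for standard facts on CAT(0) and Gromov hyperbolic spaces.

Let $Q$ be a hyperbolic table. Fix an integer $m$ such that $m\theta>\pi$ for every corner angle $\theta$. View $Q$ as an orbifold whose sides are mirrors and whose corners carry the dihedral group of order $2m$. By the Gauss--Bonnet formula its orbifold Euler characteristic is
$$
\frac1{2\pi}\Big(-\int_{\partial Q}\kappa\,ds+\sum_{\text{corners}}\big(\tfrac\pi m-\theta\big)\Big)<0 .
$$
Hence, as a topological orbifold, $Q=X/\Gamma$, where $X$ is the open unit disc and $\Gamma$ is a discrete cocompact group of isometries of the Poincar\'e metric~\cite[Chapter 13]{Th}. Pulling back Euclidean length from $Q$ gives a $\Gamma$-invariant length metric $d$ on $X$. Geodesics always refer to $d$.

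The components of the preimage of $\inte Q$ are {\it tiles}. The lifts of sides are {\it edges} and the lifts of corners are {\it vertices}. The fixed line of a reflection in $\Gamma$ is a {\it wall}. Walls form a locally finite family, whose union is the union of the edges. We lift billiard trajectories and billiard loops to $X$ by passing to the adjacent tile at each contact with the boundary. Lifts of regular trajectories are also called regular.

\begin{lemma}\label{lem_basic}
The unfolding has the following properties.
\begin{enumerate}
\item[(i)] The space $(X,d)$ is proper and CAT(0), and $d$ is quasi-isometric to the Poincar\'e metric.
\item[(ii)] Every geodesic segment is a finite concatenation of arcs of edges and of straight segments whose interiors lie in tiles.
\item[(iii)] Regular trajectories are geodesics. There is $N$ such that they have at most $N$ collisions in any closed time interval of length one.
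\item[(iv)] Let $D\subset X$ be convex and isometric to a Euclidean strip or to a nondegenerate Euclidean triangle. Then a regular segment contained in a side of $D$ has no dispersing collision in its interior.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each point of $Q$ has small neighborhoods which are piecewise smooth Jordan domains. These are CAT(0) in their inner metric~\cite{Bi}, and arcs of sides are geodesics in them. By Reshetnyak's gluing theorem~\cite[II.11.1]{BH}, $X$ is locally CAT(0) away from the vertices. At a vertex, $m$ consecutive sectors glue to a CAT(0) space. Its two free sides form a geodesic because $m\theta>\pi$, so its double is CAT(0) as well. Now apply the Cartan--Hadamard theorem and the \v Svarc--Milnor lemma.

(ii) A wall is the fixed set of an isometry, so it is convex. A segment therefore meets finitely many walls, each in a connected set.

(iii) Near a collision the side lies behind its tangent line, and the reflected path is the shortest one that touches this line. Thus regular trajectories are local geodesics, hence geodesics. They cross each wall at most once, and the number of walls meeting a unit ball is bounded.

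(iv) The set $D$ contains a one-sided neighborhood of the interior of the segment. If there were a dispersing collision, the interior of $D$ would contain an arc of a dispersing edge. This arc and a short segment tangent to it are two geodesics which issue from one point and diverge quadratically. That cannot happen in the Euclidean plane.
\end{proof}

By (i), the Gromov compactification of $X$ is the closed disc $\bar X=X\cup S^1$. Each point of $X$ is joined to each point of $S^1$ by a unique ray. An element $g\in\Gamma$ of infinite order has a repelling fixed point $g^-\in S^1$ and an attracting fixed point $g^+\in S^1$. It translates an axis from $g^-$ to $g^+$ by the amount $\ell(g)=\lim_n d(x,g^nx)/n$.

Lifting a billiard loop $c$ produces a conjugacy class in $\Gamma$, which depends only on the type of $c$. If $c$ is a periodic orbit and $g$ is in this class, then a lift of $c$ is an axis of $g$, and the length of $c$ is $\ell(g)$. Conversely, a regular axis of $g$ projects to a periodic orbit whose class contains $g$. Projecting a path from $x$ to $gx$ defines a homomorphism $g\mapsto[g]\in H_1(Q,\Z)$, and $[g]=[c]$.

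Given a marking $\Phi\colon Q_1\to Q_2$ of hyperbolic tables, we choose one $m$ for both and identify the orbifolds by $\Phi$. We then have one disc $X$, one group $\Gamma$, and two metrics $d_1$ and $d_2$.

\subsection{The Liouville current}
Let $T^1X$ be the set of unit vectors based in tiles. Let $\mu$ be the Liouville measure on it, and let $\phi^t$ be the lifted billiard flow. Denote by $\cR$ the set of oriented regular geodesic lines which have a dispersing collision. Almost every $v$ is tangent to a line $\gamma_v\in\cR$, whose endpoints we call $v^-$ and $v^+$. Since $\mu$ is invariant, $d\mu=d\lambda\,dt$ for a measure $\lambda$ on $\cR$. On the lines which cross a straight segment or an edge at arclength $t$ and angle $\theta$, we have
\begin{equation}\label{eq_liouville}
d\lambda=|\sin\theta|\,dt\,d\theta .
\end{equation}

By the flat strip theorem~\cite[II.2.13]{BH} and Lemma~\ref{lem_basic}(iv), a line in $\cR$ is the only geodesic which joins its endpoints. So we regard $\cR$ as a subset of $S^1\times S^1$ and $\lambda$ as a measure on $S^1\times S^1$. This measure is the {\it Liouville current}. It is invariant under $\Gamma$ and under the flip $(a,b)\mapsto(b,a)$.

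The lines meeting a given ball have finite measure, and those through a given point have measure zero. The lines ending at a given $a\in S^1$ also have measure zero, because at each point only one direction leads to $a$.

\begin{lemma}[Crofton formula]\label{lem_crofton}
For all $x,y\in X$,
$$
d(x,y)=\tfrac14\,\lambda\{\gamma\in\cR:\gamma\text{ separates }x\text{ from }y\}.
$$
\end{lemma}

\begin{proof}
Cut $[x,y]$ into pieces as in Lemma~\ref{lem_basic}(ii). The intersection of two geodesics is connected. Hence almost every line which meets $[x,y]$ meets it once, transversally, and in the interior of a piece. Such a line separates $x$ from $y$, while a line missing $[x,y]$ does not. Now integrate~\eqref{eq_liouville} over each piece.
\end{proof}

\section{Periodic cycle functionals and an abelian Livshits theorem}

In this section we show how the lengths of the elements of a semigroup determine a part of the Liouville current.

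\subsection{Periodic cycle functionals}
Fix $o\in X$. For $x\in\bar X$ set $\chi_x(\gamma)=1$ if the closure of $\gamma$ separates $x$ from $o$ in $\bar X$, and $\chi_x(\gamma)=0$ otherwise. By Lemma~\ref{lem_crofton}, the Gromov product of $x,y\in X$ is
$$
(x|y)=\tfrac12\big(d(o,x)+d(o,y)-d(x,y)\big)=\tfrac14\int\chi_x\chi_y\,d\lambda .
$$
We use the last expression to define $(x|y)$ for all $x,y\in\bar X$, except when $x=y\in S^1$. Let $I,J\subset S^1$ be disjoint closed arcs. For $a,a'\in I$ and $b,b'\in J$ put
$$
P(a,a';b,b')=2\big((a|b)+(a'|b')-(a|b')-(a'|b)\big).
$$

\begin{remark}
Geodesics with endpoints $(a,b)$, $(a',b)$, $(a',b')$, $(a,b')$ are alternately forward and backward asymptotic. Going around them along horocycles, one returns to the first geodesic with a time shift $\pm P$. In the terminology of~\cite{GRH}, this is the periodic cycle functional of a contractible loop, evaluated on the function $1$. It is also Otal's cross-ratio. For smooth negatively curved surfaces, Lemma~\ref{lem_pcf} and formula~\eqref{eq_two} below go back to~\cite{O2}.
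\end{remark}

\begin{lemma}\label{lem_pcf}
The product $(x|y)$ is finite and continuous on its domain. If $[a,a']\subset I$ and $[b,b']\subset J$ are the subarcs with the indicated endpoints, then
$$
|P(a,a';b,b')|=\lambda\big([a,a']\times[b,b']\big).
$$
\end{lemma}

\begin{proof}
Let $(x_n,y_n)\to(x,y)$ in the domain. Then $\chi_{x_n}\chi_{y_n}\to\chi_x\chi_y$ almost everywhere. By Gromov hyperbolicity, geodesics $[x_n,y_n]$ meet a fixed ball centered at $o$. Suppose that $\gamma$ separates $o$ from both $x_n$ and $y_n$. As $\gamma\cap[x_n,y_n]$ is connected, $[x_n,y_n]$ does not enter the side of $\gamma$ which contains $o$. Hence $\gamma$ meets the ball, and dominated convergence gives the first claim.

Next, $P=\frac12\int(\chi_a-\chi_{a'})(\chi_b-\chi_{b'})\,d\lambda$. Up to a null set, the integrand is nonzero exactly on the lines with one end in $[a,a']$ and the other in $[b,b']$. On these lines it is identically $1$ or identically $-1$. By flip invariance the two orientations contribute equally.
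\end{proof}

\subsection{Homologically trivial data}
The second term below is modeled on the homologically ample flows of~\cite{GRH}.

\begin{definition}
A nonempty semigroup $S\subset\Gamma$ is {\it Schottky} if there are disjoint closed arcs $I,J\subset S^1$ such that $gJ\subset\inte J$ and $g^{-1}I\subset\inte I$ for all $g\in S$. It is {\it homologically ample} if its image in $H_1(Q,\Z)$ is a group.
\end{definition}

Every element $g$ of a Schottky semigroup has infinite order, with $g^-\in I$ and $g^+\in J$. Let $A^\pm$ be the closure of $\{g^\pm:g\in S\}$. We call $A(S)=A^-\times A^+$ the {\it horseshoe} of $S$.

\begin{theorem}\label{thm_livshits}
Consider a marking between two hyperbolic tables and a Schottky semigroup $S\subset\Gamma$. Assume one of the following:
\begin{enumerate}
\item $\ell_1(g)=\ell_2(g)$ for all $g\in S$;
\item $S$ is homologically ample, and $\ell_1(g)=\ell_2(g)$ for all $g\in S$ with $[g]=0$.
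\end{enumerate}
Then $\lambda_1$ and $\lambda_2$ agree on all Borel subsets of $A(S)$.
\end{theorem}

\begin{proof}
First we work with one metric. Write $|g|=d(o,go)$. Then
$$
|gh|=|g|+|h|-2(g^{-1}o\,|\,ho),\qquad \ell(g)=|g|-2(g^{-1}o\,|\,g^+).
$$
The second identity follows from the first by taking $h=g^n$ and $n\to\infty$.

Let $g_1,\dots,g_k\in S$ and $W_n=g_1^n\cdots g_k^n$. No attracting point of an element of $S$ is a repelling point of an element of $S$. So north-south dynamics on $\bar X$ gives $g_i^n\cdots g_k^no\to g_i^+$ and $W_n^{-1}o\to g_k^-$. Moreover $W_n^+\in g_1^nJ$ and $W_n^-\in g_k^{-n}I$, so that
\begin{equation}\label{eq_ends}
W_n^+\to g_1^+,\qquad W_n^-\to g_k^- .
\end{equation}
The two identities and Lemma~\ref{lem_pcf} now yield, with $g_{k+1}=g_1$,
$$
\ell(W_n)=\sum_{i=1}^k|g_i^n|-2\sum_{i=1}^k(g_i^-|g_{i+1}^+)+o(1).
$$
It follows that for all $g,h,w\in S$
\begin{align}
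P(g^-,h^-;g^+,h^+)&=\lim_{n\to\infty}\big(\ell(g^nh^n)-\ell(g^n)-\ell(h^n)\big)\label{eq_two}\\
&=\lim_{n\to\infty}\big(\ell(g^nh^ng^nh^nw^n)-\ell(g^ng^nh^nh^nw^n)\big).\label{eq_five}
\end{align}
In case (1) we use~\eqref{eq_two}. In case (2) we choose $w\in S$ with $[w]=-2[g]-2[h]$, which makes both words in~\eqref{eq_five} homologically trivial. In either case $P_1=P_2$ at $(g^-,h^-;g^+,h^+)$ for all $g,h\in S$.

By~\eqref{eq_ends}, the pairs $(g^-,g^+)$ with $g\in S$ are dense in $A(S)$. Lemma~\ref{lem_pcf} therefore shows that $\lambda_1$ and $\lambda_2$ give the same finite mass to every box $[a,a']\times[b,b']$ with $a,a'\in A^-$ and $b,b'\in A^+$. These boxes, together with the empty set, are closed under intersection, and one of them contains all the others. So the measures agree on the $\sigma$-algebra which they generate. Each of $A^\pm$ is obtained from an arc with endpoints in $A^\pm$ by removing countably many open arcs with endpoints in $A^\pm$. Hence this $\sigma$-algebra contains $A(S)$ and all its Borel subsets.
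\end{proof}

\section{Horseshoes of regular orbits}

Theorem~\ref{thm_livshits} is useful to us only for semigroups whose elements are represented by true billiard orbits. We now produce enough of them. The construction is in the spirit of Katok's horseshoes~\cite{K}, but convexity allows a direct proof.

\begin{theorem}\label{thm_horseshoe}
Let $Q$ be a hyperbolic table. There is a countable family of Schottky semigroups $S\subset\Gamma$ such that
\begin{enumerate}
\item[(i)] every element of every $S$ has a regular axis;
\item[(ii)] the union of the horseshoes $A(S)$ has full $\lambda$-measure;
\item[(iii)] if the billiard flow is ergodic, then every $S$ is homologically ample.
\end{enumerate}
\end{theorem}

\subsection{Orbits which approach singularities slowly}
A {\it flight} is a piece of a regular trajectory between consecutive collisions. We use the same word for the first and last pieces of a finite trajectory. Let $\hat Q$ be $Q$ itself if $Q$ is planar, and the preimage of $Q$ in $\R^2$ otherwise. Let $\Sigma$ be the closed set of unit vectors which are based at a corner of $\hat Q$ or are tangent to a side. We view a flight $F$ as a segment in $\hat Q$ with direction $u$, and put
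$$
\rho(F)=\min\big\{1,\ \operatorname{dist}(F\times\{u\},\Sigma)\big\}>0 .
$$
Here the distance between $(x,u)$ and $(x',u')$ is $|x-x'|+|u-u'|$. If $F$ meets a side at angle $\psi$, then $\sin\psi\ge\rho(F)/2$.

Let $\kappa_0>0$ be the minimal curvature of the dispersing sides, and set $\beta=(1+\kappa_0)^{-1/(N+1)}$. For $0<\delta<1$ let $\Lambda_\delta$ be the set of $v\in T^1X$ with the following two properties. First, $v$ is based at distance at least $2\delta$ from the walls. Second, $v$ is tangent to a line in $\cR$ made of consecutive bounded flights $F_i$, $i\in\Z$, with $v$ on $F_0$, and
$$
\rho(F_i)^2\ge\delta\beta^{j_i}\quad\text{for all }i,
$$
where $j_i$ is the number of dispersing collisions between $F_0$ and $F_i$. The set $\Lambda_\delta$ is invariant under $\Gamma$ and under $v\mapsto-v$.

\begin{lemma}\label{lem_full}
The union of the sets $\Lambda_\delta$ has full measure.
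\end{lemma}

\begin{proof}
The collision map preserves the finite measure $\nu$ on the flights in $Q$ given by~\eqref{eq_liouville}. Locally $\nu$ is the kinematic measure on lines in $\R^2$. Suppose $\rho(F)<r<1$. After a lattice translation, $F$ meets a fixed bounded set, and its line is $Cr$-close to a line in a fixed finite union of curves of finite length in the space of lines. These curves consist of the lines through corners and the tangents to sides. Almost every line carries at most $C$ flights meeting the bounded set. Hence $\nu\{\rho<r\}\le Cr$. By the Borel--Cantelli lemma, $\inf_i(1+i^2)\rho(F_i)>0$ for almost every orbit.

By Birkhoff's theorem, almost every orbit which visits a set visits it with positive frequency in both time directions. As $Q$ is hyperbolic, $\liminf_{|i|\to\infty}j_i/|i|>0$ almost everywhere. The lemma follows.
\end{proof}

\begin{lemma}\label{lem_tube}
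For each $\delta$ there is $\eps=\eps(\delta)>0$ with the following property. Let $v$ and $\phi^Tv$ belong to $\Lambda_\delta$, with at least one collision between their base points $x_0$ and $y_0$. If $d(x,x_0)<\eps$ and $d(y,y_0)<\eps$, then the geodesic $[x,y]$ is regular.
\end{lemma}

\begin{proof}
Recall that a normal Jacobi field $Y$ along a regular geodesic is continuous and is linear on flights. At a collision with angle $\psi$ its derivative jumps by $2\kappa Y/\sin\psi$; this is the mirror equation~\cite[Chapter 3]{CM}. In particular $|Y|$ is convex, and there are no conjugate points.

Take $\eps<\delta$. Join $x_0$ to $x$ and $y_0$ to $y$ by straight paths $x_s$ and $y_s$, $0\le s\le1$, of speed less than $\eps$. By the inverse function theorem, the set of $s$ for which $\sigma_s=[x_s,y_s]$ is regular is open. Let $U$ be its component containing $0$. For $s\in U$ the segments $\sigma_s$ form a $C^1$ family and cross the same edges. For a flight $F$ of $\sigma_s$, count the dispersing collisions of $\sigma_s$ before $F$ and after $F$, and let $j(F)$ be the smaller of the two numbers. Since both $v$ and $\phi^Tv$ are in $\Lambda_\delta$,
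\begin{equation}\label{eq_start}
\rho(F)^2\ge\delta\beta^{j(F)}\quad\text{at }s=0 .
\end{equation}

Fix $s\in U$ and let $Y$ be the normal Jacobi field of the variation. We have $|Y|\le\eps$ at both ends, hence everywhere. If $t$ is the time of a dispersing collision and is at least one unit away from the ends, then convexity and the mirror equation give
$$
|Y(t-1)|+|Y(t+1)|\ge2(1+\kappa_0)|Y(t)| .
$$
Let $t_1<\dots<t_k$ be the times of all dispersing collisions. By Lemma~\ref{lem_basic}(iii), convexity and induction on $q$, we get $|Y|\le\eps(1+\kappa_0)^{-q}$ on $[t_{q(N+1)},t_{k+1-q(N+1)}]$ whenever this interval is nonempty. Thus $|Y|\le C\eps\beta^{j(F)}$ on every flight $F$.

Convexity also gives $|Y'(t)|\le\max|Y(t\pm1)|$ when $t$ is at least one unit away from the ends. Near the ends we have $j(F)\le N$, and there we use the bound $|Y'|\le2\eps/\delta$. It holds on the first and last flights, whose lengths are at least $\delta$, and hence everywhere by convexity. Altogether
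$$
|Y|+|Y'|\le C\eps\delta^{-1}\beta^{j(F)}\quad\text{on }F .
$$

As $s$ varies, the direction of $F$ turns with speed $|Y'|$. Its collision points move with speed $|Y|/\sin\psi\le2|Y|/\rho(F)$. The free ends $x_s$, $y_s$ move with speed less than $\eps$ and belong to flights with $j=0$. So $\rho(F)$ is locally Lipschitz in $s$, and
$$
\Big|\frac{d}{ds}\rho(F)^2\Big|\le C\eps\delta^{-1}\beta^{j(F)}.
$$
If $C\eps\le\delta^2/2$, then~\eqref{eq_start} implies $\rho(F)^2\ge\frac12\delta\beta^{j(F)}$ throughout $U$.

Consequently, as $s\to\sup U$, the flights and their directions converge, and the limits stay away from $\Sigma$. No flight shrinks to a point, because the direction of a short chord of a side is nearly tangent to it. No limit segment touches the boundary at an interior point, since this would be a corner or a tangency. The limit is therefore a regular trajectory. Hence $U$ is closed, and $U=[0,1]$.
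\end{proof}

\subsection{Gates}
A {\it gate} is a triple $G=(B,I,J)$, where $B$ is an open Euclidean disc in a tile, $I$ and $J$ are disjoint nondegenerate closed arcs of $S^1$, and every geodesic from $I$ to $J$ meets $B$. The group $\Gamma$ acts on gates. The reverse of $G$ is $\bar G=(B,J,I)$.

Given another gate $G'=(B',I',J')$, we write $G\to G'$ if $\inte J\cup\inte I'=S^1$ and every geodesic segment from $B$ to $B'$ is regular. In this case $J'\subset\inte J$ and $I\subset\inte I'$. We write $G\rightsquigarrow G'$ if a chain of one or more arrows leads from $G$ to $G'$. The definition is symmetric under time reversal:
\begin{equation}\label{eq_reverse}
G\rightsquigarrow G'\quad\Longleftrightarrow\quad\bar G'\rightsquigarrow\bar G .
\end{equation}
The set $S(G)=\{g\in\Gamma:G\rightsquigarrow gG\}$ is a Schottky semigroup whenever it is nonempty. By~\eqref{eq_reverse} we have $S(\bar G)=S(G)^{-1}$.

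\begin{proof}[Proof of Theorem~\ref{thm_horseshoe}]
Our semigroups will be of the form $S(G)$, and (i) holds for all such semigroups. Indeed, let $G=G_0\to\dots\to G_k=gG$. Extend the chain by $G_{i+k}=gG_i$, and write $G_i=(B_i,I_i,J_i)$. The arcs are nested, so $g^-\in I_i$ and $g^+\in J_i$ for all $i$. Hence an axis of $g$ contains points $p_i\in B_i$ with $p_{i+k}=gp_i$. The segments $[p_i,p_{i+1}]$ are regular, cover the axis, and have their endpoints in tiles. So the axis is regular.

Now let $G=(B,I,J)$ be a gate with $\operatorname{diam}B<\eps(\delta)$, and let $I_*\subset\inte I$ and $J_*\subset\inte J$ be closed arcs. We call
$$
K=\{v\in\Lambda_\delta:\ v\text{ is based in }B,\ v^-\in I_*,\ v^+\in J_*\}
$$
a {\it block} with gate $G$. Then $-K$ is a block with gate $\bar G$.

Every $v\in\Lambda_\delta$ lies in a block. To see this, take a small disc $B$ containing the base point of $v$. If no arcs around $v^-$ and $v^+$ made a gate with $B$, a limit of geodesics avoiding $B$ would be a second geodesic from $v^-$ to $v^+$. The number $\delta$, the disc and the arcs can be chosen from fixed countable families. So, by Lemma~\ref{lem_full}, countably many blocks of positive measure cover almost all of $T^1X$. We take the semigroups $S(G)$ of their gates.

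\begin{lemma}\label{lem_return}
Let $K$, $K'$ be blocks with the same $\delta$ and with gates $G$, $G'$. Suppose that $v\in K$ and $\phi^{t_n}v\in g_nK'$, where $g_n\in\Gamma$ and $t_n\to\infty$. Then $G\to g_nG'$ for large $n$, and the arcs $g_nJ'$ shrink to $v^+$.
\end{lemma}

\begin{proof}
Let $x$ be the base point of $v$. The point $g_nx$ stays at bounded distance from the base point of $\phi^{t_n}v$, so $g_nx\to v^+$. The point $g_n^{-1}x$ lies at distance $t_n$ along the backward ray of a vector of $K'$. Hence these points accumulate only in $I'_*\subset\inte I'$. By the convergence property of isometries of the Poincar\'e disc, $g_n\to v^+$ uniformly on $S^1\setminus\inte I'$. This gives both assertions about arcs. The segments from $B$ to $g_nB'$ are regular by Lemma~\ref{lem_tube}.
\end{proof}

Let $K$ be one of the chosen blocks and let $G$ be its gate. By Poincar\'e recurrence, Lemma~\ref{lem_return} applies with $K'=K$ to almost every $v\in K$. It gives elements $g_n\in S(G)$, and $g_n^+\to v^+$ because $g_n^+\in g_nJ$. So $S(G)$ is nonempty and $v^+\in A^+$. The same argument for $-K$ shows that $v^-\in A^-$ for almost every $v\in K$. This proves (ii).

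Finally, assume that the flow is ergodic. Then Lemma~\ref{lem_return} also applies to the pairs $(K,-K)$ and $(-K,K)$. We get $p,q\in\Gamma$ with $G\to p\bar G$ and $\bar G\to qG$. By~\eqref{eq_reverse} we also have $G\rightsquigarrow p^{-1}\bar G$ and $\bar G\rightsquigarrow q^{-1}G$. Therefore, for every $g\in S(G)$,
$$
G\rightsquigarrow p\bar G\rightsquigarrow pg^{-1}\bar G\rightsquigarrow pg^{-1}qG\rightsquigarrow pg^{-1}qp^{-1}\bar G\rightsquigarrow pg^{-1}qp^{-1}q^{-1}G .
$$
Thus $S(G)$ contains an element of class $-[g]$, which proves (iii).
\end{proof}

\section{Rigidity of the Liouville current}

Here we show that the current determines the table. The comparison of angles in Lemma~\ref{lem_angles} is Otal's method~\cite{O1}, which was applied to Sinai tables with finite horizon in~\cite{FL}. We give a version which needs only almost everywhere defined maps. Since the tiles are flat, a further argument is required after that, as in~\cite{CFF}.

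\begin{theorem}\label{thm_current}
Consider a marking between two hyperbolic tables. If $\lambda_1=\lambda_2$, then there is a $\Gamma$-equivariant isometry $(X,d_1)\to(X,d_2)$.
\end{theorem}

\begin{proof}
Write $\lambda$ for the common current. Almost every pair of endpoints belongs to $\cR_1\cap\cR_2$. For such a pair we denote the $d_1$-geodesic by $\gamma$ and the $d_2$-geodesic by $\gamma'$.

Two distinct regular lines cross if and only if their endpoints are linked, and then they cross once and transversally. Let $R_\theta$ denote rotation by $\theta$. In either metric, almost every positively linked pair of oriented lines has the form $(\gamma_v,\gamma_{R_\theta v})$ for a unique $v\in T^1X$ and $\theta\in(0,\pi)$. By~\eqref{eq_liouville}, in these coordinates
\begin{equation}\label{eq_pairs}
d(\lambda\times\lambda)=\sin\theta\,d\mu_i(v)\,d\theta .
\end{equation}
If a pair has coordinates $(v,\theta)$ for $d_1$, let $\theta'(v,\theta)$ be its angle for $d_2$.

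\begin{lemma}\label{lem_angles}
We have $\theta'(v,\theta)=\theta$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\Omega_i$ be the quotient of the $d_i$-unit tangent bundle by the orientation preserving subgroup of $\Gamma$. By~\eqref{eq_pairs}, the spaces $\Omega_1$ and $\Omega_2$ have the same finite measure, and
\begin{equation}\label{eq_same}
\int_0^\pi\!\!\int_{\Omega_1}\Psi(\theta')\sin\theta\,d\mu_1\,d\theta=\int_0^\pi\!\!\int_{\Omega_1}\Psi(\theta)\sin\theta\,d\mu_1\,d\theta
\end{equation}
for every Borel function $\Psi\ge0$. Put $H(\theta)=\int_{\Omega_1}(\theta'(v,\theta)-\theta)\,d\mu_1(v)$. Rotations preserve $\mu_1$, and $\theta'(v,\theta)+\theta'(R_\theta v,\pi-\theta)=\pi$. Hence $\int_0^\pi H\,d\theta=0$.

Let $\theta_1,\theta_2,\theta_3>0$ have sum $\pi$, and let $\gamma_1,\gamma_2,\gamma_3$ be tangent to $v$, $R_{\theta_1}v$, $R_{\theta_1+\theta_2}v$. For almost every choice, the lines $\gamma_1',\gamma_2',\gamma_3'$ cross pairwise at points of tiles. Consider the angles
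\begin{equation}\label{eq_three}
\theta'(v,\theta_1),\qquad\theta'(R_{\theta_1}v,\theta_2),\qquad\theta'(R_{\theta_1+\theta_2}v,\theta_3).
\end{equation}
If the three lines are concurrent, these angles add up to $\pi$. Otherwise the lines bound a triangle, and~\eqref{eq_three} are its interior angles. Indeed, $\gamma_3'$ separates the forward ends of $\gamma_1'$ and $\gamma_2'$ from their backward ends. So the two sides issuing from $\gamma_1'\cap\gamma_2'$ both point forward or both point backward, and the other vertices are similar. Since $d_2$ is CAT(0), the sum of the angles is at most $\pi$.

Integration in $v$ gives $H(\theta_1)+H(\theta_2)+H(\theta_3)\le0$ almost everywhere. Integration over the simplex of triples then gives $\int_0^\pi(\pi-\theta)H(\theta)\,d\theta\le0$. Hence
\begin{equation}\label{eq_moment}
\int_0^\pi\big(\theta-\tfrac\pi2\big)H(\theta)\,d\theta\ge0 .
\end{equation}
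Define $\Psi$ on $(0,\pi)$ by $\Psi(\frac\pi2)=0$ and $\dot\Psi(\theta)=(\theta-\frac\pi2)/\sin\theta$. This function is nonnegative and strictly convex, and $\Psi(\theta)\sin\theta$ is bounded. By~\eqref{eq_same} and~\eqref{eq_moment},
$$
\int_0^\pi\!\!\int_{\Omega_1}\Big(\Psi(\theta')-\Psi(\theta)-\dot\Psi(\theta)(\theta'-\theta)\Big)\sin\theta\,d\mu_1\,d\theta\le0 .
$$
The integrand is nonnegative, and it vanishes only where $\theta'=\theta$.
\end{proof}

\begin{lemma}\label{lem_slide}
For almost every $\gamma$, the lines $\gamma$ and $\gamma'$ have unit speed parametrizations with the following property. For almost every $(t,\theta)$, if $\sigma$ crosses $\gamma$ at $\gamma(t)$ with angle $\theta$, then $\sigma'$ passes through $\gamma'(t)$.
\end{lemma}

\begin{proof}
Start with any unit speed parametrizations, and let $\sigma'$ cross $\gamma'$ at time $t'=t'(t,\theta)$. By Lemma~\ref{lem_angles} and~\eqref{eq_liouville}, the map $(t,\theta)\mapsto(t',\theta)$ preserves the measure $\sin\theta\,dt\,d\theta$ on $\R\times(0,\pi)$. So for almost every $\theta$ the map $t\mapsto t'$ preserves Lebesgue measure.

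Two lines which cross a third one at different points with the same angle are disjoint, by the CAT(0) inequality for angles. The order in which disjoint lines of $\cR$ cross a third one can be read from their endpoints. Hence $t\mapsto t'$ is increasing on a set of full measure. It follows that $t'=t+c(\theta)$ almost everywhere, for some function $c$.

It remains to see that $c$ is almost everywhere constant. By Lemma~\ref{lem_angles} and Fubini's theorem, the following holds for almost all $\gamma$, $\theta_1$, $\theta_2$ and $t$. If $\sigma_1$, $\sigma_2$ cross $\gamma$ at $\gamma(t)$ with angles $\theta_1$, $\theta_2$, then $\gamma',\sigma_1',\sigma_2'$ have the same pairwise angles as $\gamma,\sigma_1,\sigma_2$. If $c(\theta_1)\ne c(\theta_2)$, they bound a triangle whose angles are positive and add up to $\pi$. This triangle is flat~\cite[II.2.9]{BH}. Its side on $\gamma'$ runs between the times $t+c(\theta_1)$ and $t+c(\theta_2)$. For an open interval of $t$ this side has a dispersing collision in its interior, which contradicts Lemma~\ref{lem_basic}(iv).
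\end{proof}

We can now construct the isometry. With the parametrizations of Lemma~\ref{lem_slide}, put $f(\dot\gamma(t))=\gamma'(t)$. For almost every pair of unit vectors $u,v$ with a common base point, both $f(u)$ and $f(v)$ equal the point $\gamma_u'\cap\gamma_v'$. So $f$ descends to an almost everywhere defined equivariant map $F\colon X\to X$, and for almost every $\gamma$
\begin{equation}\label{eq_F}
F(\gamma(t))=\gamma'(t)\quad\text{for almost every }t .
\end{equation}

Let $D$ be a Euclidean disc in a tile of $(X,d_1)$. By~\eqref{eq_F} we have $d_2(Fx,Fy)=d_1(x,y)$ for almost all $(x,y)\in D\times D$. Hence $F$ agrees almost everywhere on $D$ with an isometric embedding. After a change on a null set, $F$ is locally isometric on each tile. It extends to the closure of the tile without increasing lengths of paths.

By~\eqref{eq_F}, the extensions from the two sides of an edge agree at the collision points of almost all lines. These points are dense in the edge. So $F$ is well defined on $X$, and by Lemma~\ref{lem_basic}(ii) it is 1-Lipschitz from $d_1$ to $d_2$. It maps almost every $\gamma$ onto $\gamma'$.

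Exchanging the metrics, we get a 1-Lipschitz map $F'$ which takes almost every $\gamma'$ onto $\gamma$. Both $F'\circ F$ and $F\circ F'$ fix the crossing point of almost every linked pair of lines, and such points are dense. Hence $F'=F^{-1}$ and $F$ is an isometry.
\end{proof}

\section{Marked length spectrum rigidity}

We are ready for the main results. Let $\Phi\colon Q_1\to Q_2$ be a marking. We say that $\Phi$ {\it matches} a periodic orbit $c$ of $Q_1$ if $Q_2$ has a periodic orbit with the type of $\Phi\circ c$ and the length of $c$. Two tables have the same marked length spectrum, with respect to $\Phi$, when both $\Phi$ and $\Phi^{-1}$ match all periodic orbits.

\begin{theorem}\label{thm_main}
Let $Q_1$ and $Q_2$ be hyperbolic tables which have the same marked length spectrum with respect to a marking $\Phi$. Then $Q_1$ and $Q_2$ are isometric. Moreover, $\Phi$ is homotopic to an isometry through maps which send each side into the corresponding side.
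\end{theorem}

For ergodic billiards the hypothesis can be weakened in two ways. Only homologically trivial orbits are needed, and only those of one table.

\begin{theorem}\label{thm_sharp}
Let $Q_1$ and $Q_2$ be Sinai tables or, more generally, hyperbolic tables with ergodic billiard flows. Assume that a marking $\Phi$ matches every periodic orbit $c$ of $Q_1$ with $[c]=0$ in $H_1(Q_1,\Z)$. Then the conclusion of Theorem~\ref{thm_main} holds.
\end{theorem}

\begin{remark}\label{rmk_motion}
An isometry of tables is locally a Euclidean motion. Hence isometric planar tables are congruent. Applied to a collar of each scatterer, this shows that an isometry of Sinai tables extends to an isometry of the ambient tori.
\end{remark}

\begin{proof}[Proof of Theorems~\ref{thm_main} and~\ref{thm_sharp}]
Apply Theorem~\ref{thm_horseshoe} to $Q_1$, and let $S$ be one of the resulting semigroups. Each $g\in S$ has a regular $d_1$-axis, which projects to a periodic orbit $c$ of length $\ell_1(g)$ and class $[g]$. If $\Phi$ matches $c$, then the corresponding orbit of $Q_2$ lifts to a $d_2$-axis of $g$, and so $\ell_2(g)=\ell_1(g)$. Thus hypothesis (1) of Theorem~\ref{thm_livshits} holds in the setting of Theorem~\ref{thm_main}, and hypothesis (2) holds in the setting of Theorem~\ref{thm_sharp}.

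Let $Z$ be the union of all $\Gamma$-translates of the horseshoes $A(S)$. It is a countable union of sets on whose Borel subsets $\lambda_1$ and $\lambda_2$ agree, and it has full $\lambda_1$-measure. Hence
$$
\lambda_1=\lambda_2|_Z\le\lambda_2 .
$$
In Theorem~\ref{thm_main} the opposite inequality follows by symmetry. In Theorem~\ref{thm_sharp} the set $Z$ defines an invariant set of positive measure for the billiard flow of $Q_2$, so by ergodicity it has full $\lambda_2$-measure. In both cases $\lambda_1=\lambda_2$.

Theorem~\ref{thm_current} provides an equivariant isometry $F\colon(X,d_1)\to(X,d_2)$, which descends to an isometry $Q_1\to Q_2$. By equivariance, $F$ preserves every wall and fixes every vertex, so it preserves every edge. Edges are convex. Therefore the homotopy from the identity to $F$ along $d_2$-geodesics is equivariant and preserves the edges. It descends to the required homotopy.
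\end{proof}

The lift of a Sinai billiard to $\R^2$ is called a {\it periodic Lorentz gas}. A homologically trivial periodic orbit lifts to a closed orbit of the gas. Together with Remark~\ref{rmk_motion}, this gives the following.

\begin{corollary}
Suppose that a marking between two Sinai tables matches all periodic orbits of the first table which lift to closed orbits in the plane. Then a Euclidean motion carries one Lorentz gas onto the other.
\end{corollary}

\begin{remark}
No finite set of orbits would do. One can deform a short arc of a scatterer which is disjoint from finitely many given orbits, and this leaves their types and lengths unchanged.
\end{remark}

Our proof needs positive corner angles to obtain a cocompact unfolding. It also needs the homotopical part of the type to identify the two circles at infinity when the table is not simply connected.

\begin{question}
Does Theorem~\ref{thm_main} hold for dispersing tables with cusps? Does it hold for Sinai tables if an orbit is marked only by the sequence of scatterers which its lift to the plane visits?
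\end{question}

\begin{thebibliography}{BDKL}

\bibitem[BDKL]{BDKL} P. B\'alint, J. De Simoi, V. Kaloshin, M. Leguil, {\it Marked length spectrum, homoclinic orbits and the geometry of open dispersing billiards.} Comm. Math. Phys. 374 (2020).

\bibitem[BL]{BL} A. Bankovic, C. Leininger, {\it Marked-length-spectral rigidity for flat metrics.} Trans. Amer. Math. Soc. 370 (2018).

\bibitem[Bi]{Bi} R. Bishop, {\it The intrinsic geometry of a Jordan domain.} Int. Electron. J. Geom. 1 (2008).

\bibitem[BH]{BH} M. Bridson, A. Haefliger, {\it Metric spaces of non-positive curvature.} Springer, 1999.

\bibitem[BFK]{BFK} D. Burago, S. Ferleger, A. Kononenko, {\it Uniform estimates on the number of collisions in semi-dispersing billiards.} Ann. of Math. 147 (1998).

\bibitem[CM]{CM} N. Chernov, R. Markarian, {\it Chaotic billiards.} Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem[Co]{Co} D. Constantine, {\it Marked length spectrum rigidity in nonpositive curvature with singularities.} Indiana Univ. Math. J. 67 (2018).

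\bibitem[Cr]{Cr} C. Croke, {\it Rigidity for surfaces of nonpositive curvature.} Comment. Math. Helv. 65 (1990).

\bibitem[CFF]{CFF} C. Croke, A. Fathi, J. Feldman, {\it The marked length-spectrum of a surface of nonpositive curvature.} Topology 31 (1992).

\bibitem[DKL]{DKL} J. De Simoi, V. Kaloshin, M. Leguil, {\it Marked length spectral determination of analytic chaotic billiards with axial symmetries.} Invent. Math. 233 (2023).

\bibitem[DELS]{DELS} M. Duchin, V. Erlandsson, C. Leininger, C. Sadanand, {\it You can hear the shape of a billiard table: symbolic dynamics and rigidity for flat surfaces.} Comment. Math. Helv. 96 (2021).

\bibitem[FL]{FL} D. Finamore, M. Leguil, {\it A CAT(0)-approach to the marked length spectral rigidity of Sinai billiards.} arXiv preprint, 2025.

\bibitem[GRH]{GRH} A. Gogolev, F. Rodriguez Hertz, {\it Abelian Livshits theorems and geometric applications.} arXiv preprint, 2020.

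\bibitem[K]{K} A. Katok, {\it Lyapunov exponents, entropy and periodic orbits for diffeomorphisms.} Publ. Math. IH\'ES 51 (1980).

\bibitem[O1]{O1} J.-P. Otal, {\it Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative.} Ann. of Math. 131 (1990).

\bibitem[O2]{O2} J.-P. Otal, {\it Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative.} Rev. Mat. Iberoamericana 8 (1992).

\bibitem[Si]{Si} Ya. Sinai, {\it Dynamical systems with elastic reflections. Ergodic properties of dispersing billiards.} Russian Math. Surveys 25 (1970).

\bibitem[Th]{Th} W. Thurston, {\it The geometry and topology of three-manifolds.} Lecture notes, Princeton University, 1980.

\end{thebibliography}

\end{document}
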